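\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\rev}{\textup{\textsc{Rev}}}
\newcommand{\wel}{\textup{\textsc{Wel}}}
\newcommand{\comp}{\textup{\textsc{Comp}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tame}{\mathcal{T}_m^\beta}

\title{The Competition Complexity of Arbitrary Combinatorial Buyers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Bulow--Klemperer theorem bounds the number of bidders with which a simple, prior-independent auction matches the optimal revenue from $n$ bidders. For $m$ heterogeneous items, the known theorems concern additive or constrained-additive buyers, usually with independent item values. We prove one for \emph{arbitrary} monotone valuations, allowing any complementarities and any correlation across bundles. The only assumption is a tail condition on a single buyer. It holds whenever the value of the grand bundle has a monotone hazard rate, and whenever the valuation is generated by independent regular factors.

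We show that $\Theta(n\log(\min\{n,m\}/\eps))$ bidders in expectation are necessary and sufficient for a truthful prior-independent auction to earn a $(1-\eps)$ fraction of the optimal (randomized, prior-dependent, Bayesian-truthful) revenue from $n$ bidders. In particular, $\eps=0$ is unattainable. The auction is essentially VCG with a random number of bidders and an occasional entry fee. It never uses more than $O((n/\eps)\log(2\min\{n,m\}))$ bidders, and we show that this worst-case dependence on $\eps$ is optimal up to logarithmic factors.
\end{abstract}

\section{Introduction}

Revenue-optimal auctions for several items are complicated. With one buyer and two items they may already need lotteries and infinite menus~\cite{DDT17}, and if the buyer's values are correlated, every finite menu can be infinitely far from optimal~\cite{BCKW15,HN13}. Resource augmentation asks whether a seller can avoid all this by finding more bidders. Bulow and Klemperer~\cite{BK96} show that for one item and i.i.d.\ regular bidders, a second-price auction with one more bidder beats the optimal auction. Eden et al.~\cite{EFFTW17} call the corresponding number of bidders in a multi-item setting its \emph{competition complexity}.

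For additive buyers over $m$ independent regular items, the competition complexity of VCG is now known. It is $\Theta(n\log(2+m/n))$ when $n\le m$~\cite{FFR18,BW19}. When $n\ge m$ it is $\Theta(\sqrt{nm})$, by the upper bound of~\cite{BW19} and the lower bound of Derakhshan, Ryu, Weinberg and Xue~\cite{DRWX24}. If a $(1-\eps)$ fraction of the optimal revenue suffices, then a prior-independent auction with entry fees needs only $O_\eps(n)$ bidders~\cite{CS21}.

These results rely on structure that combinatorial auctions often lack. Spectrum licenses and landing slots are complements, and a firm's values for them are correlated. Each feature breaks one side of the usual argument. With correlation, the duality benchmark of~\cite{CDW16} no longer bounds the optimal revenue. With complements, VCG can earn nothing in a valuable market, and adding a bidder can destroy its revenue~\cite{AM06}. It is therefore unclear whether competition can replace optimal design in a general combinatorial auction.

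We show that it can, at a logarithmic cost. Some tail assumption is needed even for one item. Call a distribution over valuations \emph{$\beta$-tame} if a single buyer, conditioned on valuing the grand bundle above a high threshold $p$, cannot be made to pay more than $\beta p$ in expectation. Let $\tame$ be the class of all $\beta$-tame distributions over monotone valuations on $m$ items. Let $\comp^\eps_{\tame}(n)$ be the least expected number of bidders with which a truthful prior-independent auction earns a $(1-\eps)$ fraction of the optimal $n$-bidder revenue throughout this class. (Section~\ref{sec:prelim} has the formal definitions.)

\medskip\noindent\textbf{Main Result:} For every constant $\beta\ge2$ and all $n\ge1$, $m\ge2$ and $0<\eps\le1/12$,
\[
\comp^\eps_{\tame}(n)=\Theta\left(n\log\frac{\min\{n,m\}}{\eps}\right).
\]
The auction is a lottery over deterministic dominant-strategy auctions, none of which uses more than $O((n/\eps)\log(2\min\{n,m\}))$ bidders.
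\medskip

For example, suppose only that the value of the grand bundle has a monotone hazard rate. Then $O(n\log 2n)$ bidders earn $99\%$ of the optimal revenue from $n$ bidders, and even $99\%$ of their optimal \emph{welfare}, however many items there are and however the smaller bundles are valued.

Unlike~\cite{EFFTW17,BW19,DRWX24}, we lose an $\eps$ fraction of the revenue. Our lower bound shows that this cannot be avoided. For additive buyers over independent items the specialized bounds above remain better. Like VCG, our auction requires exact welfare maximization.

\subsection{Main Result: Technical Highlights}

\begin{itemize}
\item We do not analyze VCG at any one market size. Its revenues at different sizes telescope: if the number of bidders $k\in\{n+1,\dots,N\}$ has probability $n/(k(k-1))$, the expected revenue is \emph{exactly} the welfare of $n$ bidders minus $n/N$ times the welfare of $N$ bidders.
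\item Both terms can have infinite expectation, as they do for equal revenue values. On each profile, however, the highest bidder's contributions to the two terms cancel. The remaining loss is $O(n/N)$ times the welfare of the other bidders, and an entry fee charged with probability $\eps/2$ recovers it. This gives a guarantee on every profile, with no distributional assumption (Theorem~\ref{thm:priorfree}).
\item We need no benchmark for the optimal multi-bidder auction. Ordinary types are charged their full welfare, and the top $1/N$ quantile is a single-buyer problem. This is the only use of tameness.
\end{itemize}

\subsection{Results of Independent Interest}

\noindent\textbf{Independent Result I:} Every valuation generated by independent regular factors is $16$-tame, regardless of the number of factors and of how each factor values bundles. This covers the class studied in~\cite{DRWX24}. For regular parameters it also covers subadditive buyers over independent items~\cite{RW15}, hypergraph valuations with complements of any degree~\cite{EFFTW21}, common base values~\cite{CMS15} and linear correlations~\cite{BDHS15}. See Section~\ref{sec:tame}.

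\medskip\noindent\textbf{Independent Result II:} For log-concave distributions over valuations, neither the entry fee nor the factor $\log\min\{n,m\}$ is needed. VCG with at most $n$ winners and $O(n\log(1/\eps))$ bidders in expectation earns a $(1-\eps)$ fraction of the optimal $n$-bidder welfare. See Section~\ref{sec:logconcave}.

\medskip\noindent\textbf{Independent Result III:} Randomizing the number of bidders improves the dependence on $\eps$ exponentially. For large $n$ and $m$, every truthful prior-independent auction with the $(1-\eps)$ guarantee must sometimes use $\Omega(n/(\eps\log(1/\eps)))$ bidders. See Section~\ref{sec:cap}.
\medskip

The upper bound also extends to non-identical bidders (Section~\ref{sec:asym}).

\subsection{Related Work}

Roughgarden, Talgam-Cohen and Yan~\cite{RTY12} prove the first multi-dimensional Bulow--Klemperer theorem, for unit-demand buyers against deterministic auctions. We borrow their device of limiting the number of winners. The results of~\cite{EFFTW17} extend to constrained-additive buyers over independent items. Beyhaghi et al.~\cite{BCFLW25} show that $\Theta(n/\alpha)$ additional bidders let VCG beat the optimal welfare for additive buyers with $\alpha$-strongly regular items; see also~\cite{LP18}. That comparison is made item by item, so it tolerates correlation but needs additivity. Huang~\cite{Huang26} shows that for one additive buyer over independent regular items, one more bidder and a grand-bundle second-price auction suffice. Hartline and Roughgarden~\cite{HR09} study duplicating non-identical single-parameter bidders. He, Li and Zhong~\cite{HLZ22} use order statistics of random subsamples to show that VCG has an asymptotically optimal worst-case revenue guarantee in combinatorial auctions. Our comparison is with the optimum for each prior, at every $n$.

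Two ingredients of our upper bound come from earlier work. Micali and Valiant~\cite{MV08} give a truthful auction for unrestricted valuations that earns an $\Omega(1/\log\min\{n,m\})$ fraction of the welfare of all bidders but the highest. Lemma~\ref{lem:fee} is a version of their result, which we prove for completeness. Cai and Saxena~\cite{CS21} observe, for additive buyers, that extra bidders either make VCG nearly optimal or raise the benchmark so much that an approximately optimal auction, run with small probability, makes up the difference. We follow this plan. Their argument rests on second-price auctions for single items, and the telescoping identity is what replaces it for general valuations. Our lower bounds hide prices drawn from an equal revenue distribution, as in the analysis of competitive auctions~\cite{GHKSW06}.

\section{Preliminaries}\label{sec:prelim}

A \emph{valuation} is a monotone function $v:2^{[m]}\to\R_{\ge0}$ with $v(\varnothing)=0$. Its \emph{grand-bundle value} is $g:=v([m])$. Bidders are risk neutral, have quasilinear utilities, and draw their valuations independently from a distribution $D$. All mechanisms are measurable. We use the following notation.
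\begin{itemize}
\item $\rev_n(D)$: the supremum of expected revenue over all randomized, Bayesian incentive compatible (BIC), interim individually rational auctions for $n$ bidders.
\item $\wel_n(D)$: the expected optimal welfare of $n$ bidders. It is at least $\rev_n(D)$.
\item $\mathcal{ER}_{\le H}$: the distribution on $[1,H]$ with $\Pr[x\ge z]=1/z$ for $z\in[1,H]$. Its mean is $1+\ln H$.
\item $\mu:=\min\{n,m\}$ and $L:=\lceil\log_2\mu\rceil+3$.
\end{itemize}

\begin{definition}[Competition Complexity]
A \emph{prior-independent auction} draws a number $K$, recruits $K$ bidders from $D$, and runs a mechanism on them. Neither the law of $K$ nor the mechanism depends on $D$. The mechanism must be truthful and individually rational on every profile of valuations, in expectation over its own coins.

For a class $\mathcal C$, $\comp^\eps_{\mathcal C}(n)$ is the infimum of $\E[K]$ over prior-independent auctions whose expected revenue is at least $(1-\eps)\rev_n(D)$ for every $D\in\mathcal C$. It counts all bidders, not only the additional ones.
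\end{definition}

\begin{definition}[Tameness]
$D$ is \emph{$\beta$-tame} if $\rev_1(D\mid g>p)\le\beta p$ for every $p\ge0$ with $0<\Pr[g>p]\le1/4$. It is \emph{strongly $\beta$-tame} if $\E[g\mid g>p]\le\beta p$ for every such $p$.
\end{definition}

Strong tameness implies tameness and depends only on the law of $g$. It holds, for example, if $g$ always lies in an interval $[a,\beta a]$. We also use a standard consequence of the payment identity.

\begin{fact}[\cite{Myerson81}]\label{fact:myerson}
Consider a truthful, individually rational mechanism for one buyer and one good, defined for all values $x$ in an interval starting at $0$, with allocation probability $y(x)$. The buyer's utility is at least $\int_0^xy(z)\,dz$, so her payment is at most $\widetilde P(x):=xy(x)-\int_0^xy(z)\,dz$. Moreover, $\widetilde P(x)$ is nonnegative and is at most her expected payment under some random nonnegative posted price that does not depend on $x$.
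\end{fact}

\section{Main Result: $\comp^\eps_{\tame}(n)=\Theta(n\log(\min\{n,m\}/\eps))$}

In Steps One to Three we fix $N>n$ valuations $v_1,\dots,v_N$, and all expectations are over the seller's coins. Each auction we define serves a uniformly random subset of these bidders. When the bidders are i.i.d., the seller therefore needs to recruit only that subset.

\subsection{Step One: VCG in a Market of Random Size}

For $B\subseteq[N]$, let $W(B)$ be the largest welfare of an allocation to at most $n$ bidders in $B$. By \emph{$n$-VCG on $B$} we mean the VCG auction over these allocations. It chooses an optimal allocation $(S_i)_{i\in B}$ and charges bidder $i$ the price $W(B\setminus\{i\})-(W(B)-v_i(S_i))\ge0$. It is truthful, gives bidder $i$ utility $W(B)-W(B\setminus\{i\})\ge0$, and has revenue
\begin{equation}\label{eq:vcg}
\sum_{i\in B}W(B\setminus\{i\})-(|B|-1)W(B).
\end{equation}

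\begin{definition}[The Random-Size Auction]
For each $k\in\{n+1,\dots,N\}$, with probability $\frac{n}{k(k-1)}$ run $n$-VCG on a uniformly random set of $k$ bidders. With the remaining probability $n/N$, do nothing.
\end{definition}

The expected number of bidders used is $\sum_{k=n+1}^Nn/(k-1)\le1+n\ln(N/n)$. From now on, $A$ denotes a uniformly random $n$-element subset of $[N]$. The limit on winners does not bind for $A$, so $W(A)$ is its optimal welfare.

\begin{lemma}\label{lem:telescope}
The Random-Size Auction has expected revenue exactly $\E[W(A)]-\frac nNW([N])$.
\end{lemma}
\begin{proof}
Let $w_k$ be the average of $W$ over all $k$-element sets. Deleting a random member of a random $k$-set leaves a random $(k-1)$-set. So by~\eqref{eq:vcg}, $n$-VCG on a random $k$-set earns $kw_{k-1}-(k-1)w_k$. The expected revenue is therefore
\[
\sum_{k=n+1}^N\frac{n\,(kw_{k-1}-(k-1)w_k)}{k(k-1)}
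=n\sum_{k=n+1}^N\left(\frac{w_{k-1}}{k-1}-\frac{w_k}{k}\right)=w_n-\frac nNw_N.\qedhere
\]
\end{proof}

The lemma does not yet give a good bound, because $W([N])$ can be nearly $N/n$ times $\E[W(A)]$. This can be caused by one very high bidder or by many moderately high ones. The next two steps treat these causes in turn.

\subsection{Step Two: Cancelling the Highest Bidder}

Let $\ast$ be the bidder with the largest grand-bundle value, with ties broken by index. Let $g_{(1)}\ge g_{(2)}$ be the two largest grand-bundle values, and put $W^-:=W([N]\setminus\{\ast\})$.

\begin{lemma}\label{lem:star}
The Random-Size Auction has expected revenue at least $\E[W(A\setminus\{\ast\})]-\frac{2n}{N}W^-$.
\end{lemma}
\begin{proof}
If $\ast\in A$, then $W(A)\ge g_{(1)}\ge W(A\setminus\{\ast\})+g_{(1)}-W^-$. This event has probability $n/N$, so
\[
\E[W(A)]\ge\E[W(A\setminus\{\ast\})]+\frac nN\left(g_{(1)}-W^-\right).
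\]
Also $W([N])\le g_{(1)}+W^-$. Substitute both bounds into Lemma~\ref{lem:telescope}.
\end{proof}

\subsection{Step Three: Recovering the Loss with Entry Fees}

The loss in Lemma~\ref{lem:star} is only a $2n/N$ fraction of $W^-$. It is therefore enough to run, rarely, an auction that extracts a small fraction of $W^-$. Write $W_{-i}:=W([N]\setminus\{i\})$, and let $u_i:=W([N])-W_{-i}$ be bidder $i$'s utility in $n$-VCG on $[N]$.

\begin{definition}[The Entry-Fee Auction]
Draw $\theta$ uniformly from the $L$ numbers $0,1,\frac12,\dots,2^{-(L-2)}$, and run $n$-VCG on $[N]$. If $u_i\ge\theta W_{-i}$, bidder $i$ receives her bundle and pays her VCG price plus the fee $\theta W_{-i}$. Otherwise she receives nothing and pays nothing.
\end{definition}

A bidder's fee does not depend on her report. Any report gives her either $0$ or at most $u_i-\theta W_{-i}$, and the truth gives her the larger of the two. So the auction is truthful and individually rational for each $\theta$.

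\begin{lemma}[after~\cite{MV08}]\label{lem:fee}
The Entry-Fee Auction has expected revenue at least $W^-/(2L)$.
\end{lemma}
\begin{proof}
We show that the revenues for the $L$ choices of $\theta$ sum to at least $W^-/2$. All payments are nonnegative.

First suppose that $u_i\ge W_{-i}$ for some $i$. Then bidder $i$ pays at least $W_{-i}$ when $\theta=1$. If $i=\ast$, this is $W^-$. Otherwise $v_i([m])\le g_{(1)}\le W_{-i}$, and so $W^-\le v_i([m])+W_{-i}\le2W_{-i}$.

Now suppose that $u_i<W_{-i}$ for all $i$. Let $f_i:=2^{-(L-2)}W_{-i}\le W([N])/(2\mu)$ be bidder $i$'s smallest positive fee. We claim that her fees, summed over $\theta$, are at least $u_i-f_i$. This is clear if $u_i<f_i$. Otherwise let $f$ be the largest fee she accepts. She rejects $\theta=1$, so $2f$ is also a possible fee and $u_i<2f$. Her fees sum to $f+f/2+\dots+f_i=2f-f_i$, which proves the claim.

When $\theta=0$ she also pays her VCG price $v_i(S_i)-u_i$. At most $\mu$ bidders have $S_i\ne\varnothing$. Summing over them gives at least $W([N])-\mu\cdot W([N])/(2\mu)\ge W^-/2$.
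\end{proof}

\begin{definition}[The Mixed Auction]
With probability $1-\eps$, run the Random-Size Auction. With probability $\eps/2$, run the Entry-Fee Auction. With probability $\eps/2$, sell the grand bundle by a second-price auction among all $N$ bidders.
\end{definition}

\begin{theorem}\label{thm:priorfree}
If $N\ge8nL/\eps$, then on every profile of $N$ valuations the Mixed Auction has expected revenue at least
\[
(1-\eps)\,\E[W(A\setminus\{\ast\})]+\frac\eps2\,g_{(2)}.
\]
\end{theorem}
\begin{proof}
Combine Lemmas~\ref{lem:star} and~\ref{lem:fee}. The coefficient of $W^-$ is at least $\frac{\eps}{4L}-\frac{2n}{N}\ge0$.
\end{proof}

\subsection{Step Four: Comparing the Mixed Auction to $\rev_n(D)$}

\begin{theorem}\label{thm:upper}
Let $0<\eps\le1/2$ and $N=\lceil(8n/\eps)\max\{L,\beta+1\}\rceil$. For every $\beta$-tame $D$, the Mixed Auction earns at least $(1-\eps)\rev_n(D)$. If $D$ is strongly $\beta$-tame, it earns at least $(1-\eps)\wel_n(D)$. The expected number of bidders is at most
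\[
1+n\ln(N/n)+\eps N=O\big(n(\beta+\log(\mu/\eps))\big).
\]
\end{theorem}
\begin{proof}
The count of bidders is immediate. Draw $v_1,\dots,v_N$ from $D$, and let $p$ be the least $x\ge0$ with $\Pr[g>x]\le1/N$. Then $\Pr[g\ge p]\ge1/N$. Since $N\ge48$,
\[
\Pr[g_{(2)}\ge p]\ge1-\left(1-\tfrac1N\right)^N-\left(1-\tfrac1N\right)^{N-1}\ge1-\tfrac1e\left(1+\tfrac{48}{47}\right)\ge\tfrac14.
\]
Hence $p\le4\E[g_{(2)}]$.

The bidders in $A$ are $n$ independent draws from $D$. Run any BIC, interim individually rational auction on them. Call a type \emph{low} if $g\le p$ and \emph{high} otherwise.

By individual rationality, the expected payments of low types are at most their expected welfare. On each profile, the welfare of the low bidders in $A$ is at most $W(A\setminus\{\ast\})+p\cdot\one(\ast\in A)$. A bidder's interim allocation and payment, restricted to high types, form a truthful and individually rational single-buyer mechanism for $D\mid g>p$. So each bidder's high types contribute at most $\Pr[g>p]\cdot\beta p\le\beta p/N$. Therefore
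\[
\rev_n(D)\le\E[W(A\setminus\{\ast\})]+(\beta+1)\frac nN\,p\le\E[W(A\setminus\{\ast\})]+\frac\eps2\,\E[g_{(2)}].
\]
If $D$ is strongly $\beta$-tame, each bidder's high types contribute at most $\beta p/N$ to the welfare, so the same bound holds for $\wel_n(D)$. Now take expectations in Theorem~\ref{thm:priorfree}. All its terms are nonnegative, so no integrability assumption is needed.
\end{proof}

\subsection{Step Five: Matching Lower Bounds}

In both lower bounds we draw $D$ itself at random. A seller who knows $D$ can charge bidders their values, while a prior-independent seller has to guess the prices. A guarantee that holds for every $D$ also holds on average, so it suffices to compare averages. The first construction gives the dependence on $n$ and $m$.

\begin{lemma}\label{lem:lb-mu}
Let $m\ge2$, $\eps\le1/2$ and $H:=\lfloor\min\{n,(m/2)^{1/3}\}\rfloor$. If a prior-independent auction earns $(1-\eps)\rev_n(D)$ for every $D$ under which $g$ is constant, then $\E[K]\ge n(\frac18\ln H-\frac12)$.
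\end{lemma}
\begin{proof}
We may assume $H\ge2$. Designate $H$ items as \emph{tokens} $c\in[H]$ and $H^3$ further items as \emph{labels} $(c,j)\in[H]\times[H^2]$. Draw numbers $x_{cj}$ independently from $\mathcal{ER}_{\le H}$, and define $D_x$ as follows. Every bidder values the grand bundle at $H$. For each $(c,j)$, with probability $1/(nH^2)$ she has label $(c,j)$. She then has value $x_{cj}$ for every proper subset of $[m]$ that contains token $c$ and label $(c,j)$. With the remaining probability $1-H/n$ she has no label. All other values are $0$.

A seller who knows $x$ can sell each token $c$, with the matching label, at price $x_{cj}$ to the first bidder who reports a label $(c,j)$. This is truthful, because a misreport can only win a worthless bundle. Hence
\[
\E_x[\rev_n(D_x)]\ge H(1-1/e)(1+\ln H)\ge\tfrac12H\ln H.
\]

We claim that a prior-independent mechanism with $k$ bidders earns at most $H+2kH/n$ on average. If $k\ge nH$, this holds because the welfare never exceeds $H^2$. So let $k<nH$. Define a bidder's \emph{net payment} as her payment minus $H$ times her probability of receiving the grand bundle. The revenue is at most $H$ plus the sum of the net payments. By individual rationality, a net payment is at most $0$ for a bidder without a label and at most $H$ for a bidder with one.

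Condition on all bidders' labels, and suppose that only bidder $i$ has label $(c,j)$. Then $x_{cj}$ is independent of the other bidders' valuations. Fix those valuations. Her net payment and her probability of receiving a proper subset containing her two items form a truthful, individually rational mechanism for one good of value $x_{cj}$. No posted price earns more than $1$ from $\mathcal{ER}_{\le H}$, so by Fact~\ref{fact:myerson} her expected net payment is at most $1$.

A labeled bidder shares her label with probability at most $k/(nH^2)\le1/H$. Her expected net payment is thus at most $2$. There are $kH/n$ labeled bidders in expectation, which proves the claim. It follows that $H+2\E[K]H/n\ge\frac14H\ln H$.
\end{proof}

The second construction gives the dependence on $\eps$.

\begin{lemma}\label{lem:lb-eps}
Let $m\ge2$ and $0<\eps\le1/12$. If a prior-independent auction earns $(1-\eps)\rev_n(D)$ for every $D$ under which $g\in[1,2]$, then $\E[K]\ge\frac n{12}\ln\frac1{6\eps}$.
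\end{lemma}
\begin{proof}
Put $\delta:=6\eps$ and $\Lambda:=\ln(1/\delta)$, and draw $x\in[\delta,1]$ with density $1/(x\Lambda)$. Under $D_x$ the bidders are additive. Item $1$ is worth $1$. Item $2$ is worth $x$ with probability $q:=\delta/(nx)$ and $0$ otherwise. The other items are worthless. Since $nq\le1$, posting prices $1$ and $x$ shows that
\[
\rev_n(D_x)\ge1+x\left(1-(1-q)^n\right)\ge1+xnq/2=1+3\eps.
\]

Fix a prior-independent mechanism with $k$ bidders. Now let a net payment be the payment minus the probability of receiving item $1$. The revenue is at most $1$ plus the sum of the net payments, and a bidder with no value for item $2$ has net payment at most $0$.

With probability at most $\min\{1,(kq)^2\}$, two or more bidders want item $2$. The net payments then total at most $x$. For each $i$, with probability at most $q$ bidder $i$ alone wants it. The other reports then do not depend on $x$, so by Fact~\ref{fact:myerson} her net payment is at most $\widetilde P_i(x)=xy_i(x)-\int_0^xy_i\ge0$ for a fixed function $y_i$ with values in $[0,1]$. The function $\widetilde P_i(x)/x^2$ is almost everywhere the derivative of $\frac1x\int_0^xy_i$, so its integral over $[\delta,1]$ is at most $1$. The average revenue is therefore at most
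\[
1+\frac1\Lambda\int_\delta^1\left(\min\left\{1,\Big(\frac{k\delta}{nx}\Big)^2\right\}+\frac\delta n\sum_{i=1}^k\frac{\widetilde P_i(x)}{x^2}\right)dx\le1+\frac{3k\delta}{n\Lambda}.
\]
Hence $1+18\eps\,\E[K]/(n\Lambda)\ge(1-\eps)(1+3\eps)\ge1+\frac32\eps$, which gives the lemma.
\end{proof}

\begin{theorem}\label{thm:main}
For every constant $\beta\ge2$ and all $n\ge1$, $m\ge2$ and $0<\eps\le1/12$, we have $\comp^\eps_{\tame}(n)=\Theta(n\log(\mu/\eps))$.
\end{theorem}
\begin{proof}
The upper bound is Theorem~\ref{thm:upper}. The distributions in Lemmas~\ref{lem:lb-mu} and~\ref{lem:lb-eps} are strongly $2$-tame. Lemma~\ref{lem:lb-eps} gives $\Omega(n\log(1/\eps))$, which suffices when $\mu$ is bounded. Lemma~\ref{lem:lb-mu} gives $\Omega(n\log\mu)$ once $\mu$ exceeds an absolute constant.
\end{proof}

\section{Standard Regularity Assumptions Imply Tameness}\label{sec:tame}

The first sufficient condition involves only the grand bundle. For $\alpha\in(0,1]$, a distribution $F$ with positive density $f$ on an interval is \emph{$\alpha$-strongly regular} if $\varphi(x)-\alpha x$ is nondecreasing, where $\varphi(x):=x-(1-F(x))/f(x)$. The case $\alpha=1$ is the monotone hazard rate condition.

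\begin{proposition}
If $g$ is $\alpha$-strongly regular, then $D$ is strongly $(3/\alpha)$-tame.
\end{proposition}
\begin{proof}
Let $q:=\Pr[g>p]\in(0,1/4]$. Since $\varphi f$ is the derivative of $-x(1-F(x))$, we have $\E[\varphi(g)\one(g\le p)]\ge-pq$ and $\E[\varphi(g)\mid g>p]\le p$. The first inequality and the monotonicity of $\varphi$ give $\varphi(p)\ge-pq/(1-q)\ge-p/3$. The second then gives $\alpha\,\E[g-p\mid g>p]\le p-\varphi(p)\le4p/3$.
\end{proof}

The second condition allows equal revenue tails, and hence infinite expected welfare. A nonnegative random variable $t$ is \emph{regular} if its revenue curve $R(s):=s\cdot\sup\{x:\Pr[t\ge x]\ge s\}$ is concave on $(0,1)$.

\begin{definition}
$D$ is \emph{generated by independent regular factors} if there are independent random elements $\omega_1,\dots,\omega_d$ and, for each $F\subseteq[d]$, a valuation $v^F$ determined by $(\omega_k)_{k\in F}$, such that:
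\begin{itemize}
\item $v^{\varnothing}=0$, and $v^{[d]}$ has law $D$;
\item $v^F(S)\le v^{F\cup G}(S)\le v^F(S)+v^G(S)$ for all $F,G\subseteq[d]$ and $S\subseteq[m]$;
\item $v^{\{k\}}=t_kb_k$, where $t_k$ is regular and $b_k$ is a fixed valuation with $b_k([m])=1$.
\end{itemize}
\end{definition}

Such a valuation is subadditive in the \emph{factors}, but it can be arbitrary in the \emph{items}. Taking $v^F(S)=v(S\cap F)$ gives subadditive buyers over independent items with regular single-item values. Taking $v^F=\sum_{k\in F}t_kb_k$ gives hypergraph valuations when each $b_k$ is single-minded, and linearly correlated additive valuations when each $b_k$ is additive.

\begin{theorem}\label{thm:factors}
Every distribution generated by independent regular factors is $16$-tame.
\end{theorem}

The reason is that, conditioned on $g>p$, the valuation is on average within $O(p)$ of its largest factor, and a one-factor buyer is single-dimensional. The proof is in Appendix~\ref{app:factors}.

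\section{Log-Concave Valuations: $O(n\log(1/\eps))$ Bidders Suffice}\label{sec:logconcave}

Call $D$ \emph{log-concave} if it is the law of $v_t$, where $t$ has a log-concave distribution on $\R^d_{\ge0}$ and each $v_t(S)$ is a nondecreasing, convex, positively homogeneous function of $t$. This includes every log-concave law of the vector $(v(S))_{S\subseteq[m]}$, such as the uniform distribution on a bounded convex set of valuations. It also includes unit-demand buyers whose item values are jointly log-concave.

\begin{theorem}\label{thm:logconcave}
If $D$ is log-concave and $N=\kappa n$ for an integer $\kappa\ge2$, the Random-Size Auction earns at least
\[
\left(1-\frac{3e(1+2\log_2\kappa)}{\kappa}\right)\wel_n(D).
\]
So some $\kappa=O(\eps^{-1}\log(1/\eps))$ yields $(1-\eps)\wel_n(D)$, with $O(n\log(1/\eps))$ bidders in expectation.
\end{theorem}

We use Borell's lemma~\cite{Borell74}: if $t$ is log-concave, $C$ is convex and symmetric, $\Pr[t\notin C]=\theta<1$ and $\lambda\ge1$, then $\Pr[t\notin\lambda C]\le\theta\,(\theta/(1-\theta))^{(\lambda-1)/2}$. Put $\lambda:=1+2\log_2\kappa$.

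\begin{lemma}\label{lem:bestof}
If $t^1,\dots,t^\kappa$ are independent copies of $t$, and $f$ is convex and nondecreasing on $\R^d_{\ge0}$, then $\E[\max_kf(t^k)]\le\E[f(3\lambda t)]$.
\end{lemma}
\begin{proof}
We may assume $f(0)=0$. For $s\ge0$, the set $C:=\{z\in\R^d:f(\lambda|z|)\le s\}$ is convex and symmetric, where $|z|$ is taken coordinatewise. Let $\theta:=\Pr[t\notin C]=\Pr[f(\lambda t)>s]$. If $\theta\le1/3$, Borell's lemma gives $\Pr[f(t)>s]=\Pr[t\notin\lambda C]\le\theta/\kappa$. So for every value of $\theta$ we have $\Pr[\max_kf(t^k)>s]\le3\theta$. Integrating over $s$ and using convexity, $\E[\max_kf(t^k)]\le3\E[f(\lambda t)]\le\E[f(3\lambda t)]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:logconcave}]
Split the $N$ bidders uniformly at random into $n$ blocks of size $\kappa$. Let $W'$ be the best welfare that uses at most one bidder from each block. In an allocation attaining $W([N])$, each winner is the only winner in her block with probability at least
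\[
\prod_{j=1}^{n-1}\left(1-\frac{\kappa-1}{N-j}\right)\ge\left(1-\frac1n\right)^{n-1}\ge\frac1e.
\]
Hence $\E[W([N])]\le e\,\E[W']$.

The optimal welfare of $n$ bidders is convex and nondecreasing in each bidder's vector $t$, and it remains so after maximizing over the choice of bidders from the other blocks. Apply Lemma~\ref{lem:bestof} to one block at a time, replacing the block by a single bidder with vector $3\lambda t$. By homogeneity, $\E[W']\le3\lambda\wel_n(D)$, which is finite because $t$ has finite mean. Lemma~\ref{lem:telescope} completes the proof.
\end{proof}

\section{A Hard Cap on Bidders: $\Omega(n/(\eps\log(1/\eps)))$ Are Necessary}\label{sec:cap}

For constant $\beta$, the Mixed Auction occasionally recruits $\Theta(nL/\eps)$ bidders. For fixed $\eps$ this is optimal by Theorem~\ref{thm:main}. The factor $1/\eps$ is nearly necessary as well.

\begin{theorem}\label{thm:cap}
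There is a constant $C$ with the following property. Let $0<\eps\le1/C$, $m\ge C\log^5(1/\eps)$ and $n\ge\exp(C\log^3(1/\eps))$. If a prior-independent auction earns $(1-\eps)\rev_n(D)$ for every $D$ under which $g=1$, then with positive probability
\[
K>\frac{n}{48\,\eps\lceil\log_2(1/\eps)\rceil}.
\]
\end{theorem}

For the smallest such $m$, Theorem~\ref{thm:upper} uses at most $O(n\eps^{-1}\log\log(1/\eps))$ bidders. The lower bound comes from free riding among complementary bidders, as in the provision of a public good~\cite{MP90}. Coalitions of about $\log(1/\eps)$ bidders jointly value the items slightly above $1$, and their information rents absorb the whole excess. The proof is in Appendix~\ref{app:cap}.

\section{Non-Identical Bidders}\label{sec:asym}

Theorem~\ref{thm:priorfree} holds on every profile, so it also applies to a pool containing copies of different bidders. For constant $\eps$ and $\beta$, it shows that $O(\log2\mu)$ copies of each bidder suffice.

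\begin{theorem}\label{thm:asym}
Let $D_1,\dots,D_n$ be $\beta$-tame and $0<\eps\le1/e$. Put $n':=\lceil n\ln(1/\eps)\rceil$ and $L':=\lceil\log_2\min\{n',m\}\rceil+3$. Let $\kappa$ be an even integer with $N:=\kappa n\ge(14n'/\eps)\max\{L',\beta+1\}$. Given $\kappa$ independent bidders from each $D_i$, the Mixed Auction with $n'$ in place of $n$ earns at least $(1-\eps)^2$ times the optimal BIC revenue from $D_1\times\dots\times D_n$.
\end{theorem}

The proof is in Appendix~\ref{app:asym}.

\section{Conclusion}

Under a single-buyer tail condition, $\Theta(n\log(\min\{n,m\}/\eps))$ bidders in expectation are necessary and sufficient to recover a $(1-\eps)$ fraction of the optimal revenue in a combinatorial auction without knowing the prior. Additivity, independence across items and the absence of complements are all unnecessary. Three questions remain.
\begin{itemize}
\item Is the factor $\log\min\{n,m\}$ needed for independent regular factors? It is needed for tame distributions, but not for log-concave ones.
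\item Under a hard cap, our upper bound has the product of $\log\min\{n,m\}$ and $1/\eps$, while the lower bounds give roughly their sum. Which is correct?
\item For which valuation classes can a polynomial-time auction achieve the same guarantee?
\end{itemize}

\begin{thebibliography}{GHKSW06}\small

\bibitem[AM06]{AM06} L.~Ausubel and P.~Milgrom. The lovely but lonely Vickrey auction. In \emph{Combinatorial Auctions}, MIT Press, 2006.

\bibitem[BCF+25]{BCFLW25} H.~Beyhaghi, L.~Cai, Y.~Feng, Y.~Li, and S.~M. Weinberg. Competition complexity in multi-item auctions: Beyond VCG and regularity. In \emph{EC}, 2025.

\bibitem[BCKW15]{BCKW15} P.~Briest, S.~Chawla, R.~Kleinberg, and S.~M. Weinberg. Pricing lotteries. \emph{J. Economic Theory}, 156, 2015.

\bibitem[BDHS15]{BDHS15} M.~Bateni, S.~Dehghani, M.~Hajiaghayi, and S.~Seddighin. Revenue maximization for selling multiple correlated items. In \emph{ESA}, 2015.

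\bibitem[BK96]{BK96} J.~Bulow and P.~Klemperer. Auctions versus negotiations. \emph{American Economic Review}, 86(1), 1996.

\bibitem[Bor74]{Borell74} C.~Borell. Convex measures on locally convex spaces. \emph{Arkiv f\"or Matematik}, 12, 1974.

\bibitem[BW19]{BW19} H.~Beyhaghi and S.~M. Weinberg. Optimal (and benchmark-optimal) competition complexity for additive buyers over independent items. In \emph{STOC}, 2019.

\bibitem[CDW16]{CDW16} Y.~Cai, N.~Devanur, and S.~M. Weinberg. A duality based unified approach to Bayesian mechanism design. In \emph{STOC}, 2016.

\bibitem[CHK07]{CHK07} S.~Chawla, J.~Hartline, and R.~Kleinberg. Algorithmic pricing via virtual valuations. In \emph{EC}, 2007.

\bibitem[CMS15]{CMS15} S.~Chawla, D.~Malec, and B.~Sivan. The power of randomness in Bayesian optimal mechanism design. \emph{Games and Economic Behavior}, 91, 2015.

\bibitem[CS21]{CS21} L.~Cai and R.~Saxena. 99\% revenue with constant enhanced competition. In \emph{EC}, 2021.

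\bibitem[DDT17]{DDT17} C.~Daskalakis, A.~Deckelbaum, and C.~Tzamos. Strong duality for a multiple-good monopolist. \emph{Econometrica}, 85(3), 2017.

\bibitem[DRWX24]{DRWX24} M.~Derakhshan, E.~Ryu, S.~M. Weinberg, and E.~Xue. Settling the competition complexity of additive buyers over independent items. In \emph{EC}, 2024. arXiv:2403.03937.

\bibitem[EFF+17]{EFFTW17} A.~Eden, M.~Feldman, O.~Friedler, I.~Talgam-Cohen, and S.~M. Weinberg. The competition complexity of auctions: A Bulow--Klemperer result for multi-dimensional bidders. In \emph{EC}, 2017.

\bibitem[EFF+21]{EFFTW21} A.~Eden, M.~Feldman, O.~Friedler, I.~Talgam-Cohen, and S.~M. Weinberg. A simple and approximately optimal mechanism for a buyer with complements. \emph{Operations Research}, 69(1), 2021.

\bibitem[FFR18]{FFR18} M.~Feldman, O.~Friedler, and A.~Rubinstein. 99\% revenue via enhanced competition. In \emph{EC}, 2018.

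\bibitem[GHK+06]{GHKSW06} A.~Goldberg, J.~Hartline, A.~Karlin, M.~Saks, and A.~Wright. Competitive auctions. \emph{Games and Economic Behavior}, 55(2), 2006.

\bibitem[HJ74]{HJ74} J.~Hoffmann-J{\o}rgensen. Sums of independent Banach space valued random variables. \emph{Studia Mathematica}, 52, 1974.

\bibitem[HLZ22]{HLZ22} W.~He, J.~Li, and W.~Zhong. Order statistics of large samples: Theory and an application to robust auction design. Working paper, 2022.

\bibitem[HN13]{HN13} S.~Hart and N.~Nisan. The menu-size complexity of auctions. In \emph{EC}, 2013.

\bibitem[HR09]{HR09} J.~Hartline and T.~Roughgarden. Simple versus optimal mechanisms. In \emph{EC}, 2009.

\bibitem[Hua26]{Huang26} Y.~Huang. A Bulow--Klemperer theorem for bundling and improved approximation bounds for simple auctions. arXiv:2610.24973, 2026.

\bibitem[LP18]{LP18} S.~Liu and C.-A. Psomas. On the competition complexity of dynamic mechanism design. In \emph{SODA}, 2018.

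\bibitem[LY13]{LY13} X.~Li and A.~C.-C. Yao. On revenue maximization for selling multiple independently distributed items. \emph{PNAS}, 110(28), 2013.

\bibitem[MP90]{MP90} G.~Mailath and A.~Postlewaite. Asymmetric information bargaining problems with many agents. \emph{Review of Economic Studies}, 57(3), 1990.

\bibitem[MV08]{MV08} S.~Micali and P.~Valiant. Resilient mechanisms for truly combinatorial auctions. Technical Report MIT-CSAIL-TR-2008-067, 2008.

\bibitem[Mye81]{Myerson81} R.~Myerson. Optimal auction design. \emph{Mathematics of Operations Research}, 6(1), 1981.

\bibitem[RTY12]{RTY12} T.~Roughgarden, I.~Talgam-Cohen, and Q.~Yan. Supply-limiting mechanisms. In \emph{EC}, 2012.

\bibitem[RW15]{RW15} A.~Rubinstein and S.~M. Weinberg. Simple mechanisms for a subadditive buyer and applications to revenue monotonicity. In \emph{EC}, 2015.

\end{thebibliography}

\appendix
\section{Deferred proofs}

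\subsection{Proofs from Section~\ref{sec:tame}}\label{app:factors}

The proof combines a core--tail split~\cite{LY13}, the stopping argument of~\cite{HJ74}, and the standard device of discounting all prices in a menu~\cite{CHK07,RW15}.

\begin{proof}[Proof of Theorem~\ref{thm:factors}]
Fix $p$ with $q:=\Pr[g>p]\in(0,1/4]$. Write $v:=v^{[d]}$, $g(F):=v^F([m])$ and $q_k:=\Pr[t_k>p]$. Since $t_k\le g$, we have $q_k\le1/4$ and $1-q\le\prod_k(1-q_k)$. Hence $\sum_kq_k\le-\ln(1-q)\le\frac43q$.

The revenue curve $R_k$ of $t_k$ is concave and nonnegative, so $R_k(s)/(1-s)$ is nondecreasing. Also $R_k(s)\le ps$ for $s>q_k$. Letting $s$ decrease to $q_k$ gives
\begin{equation}\label{eq:regtail}
x\Pr[t_k\ge x]\le\frac{pq_k}{1-q_k}\le\tfrac43\,pq_k\qquad\text{for all }x>p.
\end{equation}

\emph{A one-factor proxy.} Let $B:=\{k:t_k>p\}$. If $B\neq\varnothing$, let $k^*\in B$ maximize $t_k$ and put $v':=t_{k^*}b_{k^*}$. Otherwise put $v':=0$. For every bundle $S$,
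\[
0\le v(S)-v'(S)\le\Delta:=Z+\sum_{k\in B\setminus\{k^*\}}t_k,\qquad\text{where }Z:=g([d]\setminus B).
\]
We show that $\E[\Delta\one(g>p)]\le6pq$.

Let $\tau$ be the first $k$ with $g([k]\setminus B)>p$. It exists with probability at most $q$. When it does, $t_\tau\le p$, so $Z\le2p+g(\{\tau+1,\dots,d\}\setminus B)$. For each $k$, the variable $g(\{k+1,\dots,d\}\setminus B)$ is at most $Z$ and is independent of the event $\tau=k$. Thus $\Pr[Z>2p+x]\le q\Pr[Z>x]$ for all $x\ge0$, and so $\E[(Z-2p)^+]\le q\,\E[Z]$. As $Z\le dp$ is bounded, this gives $\E[Z]\le2p/(1-q)\le\frac83p$, and then $\E[Z\one(g>p)]\le2pq+\frac83pq$.

If $k\in B\setminus\{k^*\}$, then $t_\ell\ge t_k>p$ for some $\ell\ne k$. By independence and~\eqref{eq:regtail},
\[
\E\Big[\sum_{k\in B\setminus\{k^*\}}t_k\Big]\le\sum_kq_k\sum_\ell\tfrac43\,pq_\ell\le\left(\tfrac43\right)^3pq^2\le pq.
\]
Adding the two estimates gives $\E[\Delta\one(g>p)]\le6pq$.

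\emph{Bounding the payments.} View a truthful, individually rational mechanism for $D\mid g>p$ as a menu of priced lotteries, including the empty bundle at price $0$. Its prices are bounded below, since each type has finite utility. After taking the closure of the menu, every valuation has a best option, and the original choices remain optimal.

Let $(\pi,P)$ be the option chosen by $v$. Let $(\pi',P')$ be the option that $v'$ chooses when all prices are halved, where $P'$ is the original price. Then
\[
v(\pi)-P\ge v(\pi')-P'\qquad\text{and}\qquad v'(\pi')-P'/2\ge v'(\pi)-P/2.
\]
Adding these gives $(P-P')/2\le(v-v')(\pi)-(v-v')(\pi')\le\Delta$, so $P\le P'+2\Delta$.

If $v'=0$, then $P'\le0$. On the valuations $\{tb_k:t\ge0\}$, the halved menu is a truthful, individually rational mechanism for one good, with allocation probability $b_k(\pi')\in[0,1]$. Let $\widetilde P_k$ be its payment bound from Fact~\ref{fact:myerson}. In all cases $P'/2\le\sum_k\widetilde P_k(t_k)\one(t_k>p)$. By Fact~\ref{fact:myerson} and~\eqref{eq:regtail},
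\[
\E\big[\widetilde P_k(t_k)\one(t_k>p)\big]\le\sup_{x\ge0}\,x\Pr[t_k\ge x,\ t_k>p]\le\tfrac43\,pq_k.
\]
Therefore $\E[P\one(g>p)]\le2\left(\frac43\right)^2pq+12pq\le16pq$. Dividing by $q$ proves the theorem.
\end{proof}

\subsection{Proofs from Section~\ref{sec:cap}}\label{app:cap}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
Set
\[
r:=\lceil\log_2(1/\eps)\rceil,\quad s_0:=12\eps,\quad s_1:=\frac1{2r},\quad\kappa:=\frac{s_1}{2s_0},\quad M:=\lceil\eps^{-r(r+2)}\rceil,\quad\rho:=(2M)^{-1/r}.
\]
Then $M\rho^r=1/2$ and $\rho\le\eps^{r+2}$. For $C$ large enough we also have $r\ge2$, $s_0<s_1$, $n\ge Mr$, $r^2/n+r\rho\le1/8$ and $m\ge3r^2\ln(Mr)$. We must show that $\kappa n$ bidders do not suffice.

\emph{The instance.} Choose $M$ partitions $(P_{a1},\dots,P_{ar})$ of the items, indexed by $a\in[M]$, such that any two parts from different partitions intersect. These exist because independent uniformly random partitions fail with probability at most $(Mr)^2(1-1/r^2)^m<1$.

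Every bidder values the grand bundle at $1$. For each $(a,j)$, with probability $\rho/n$ she has label $(a,j)$, and then she has value $x_{aj}$ for every proper subset of $[m]$ that contains $P_{aj}$. Otherwise she has no label. All other values are $0$.

The vectors $x_a=(x_{a1},\dots,x_{ar})$ are drawn independently, as follows. Let $\nu$ be the law on $[s_0,s_1]$ with $\nu([s,s_1])=(s_0/s)^r$. Write $s_a:=\sum_jx_{aj}-1$. The law of $x_a$ is proportional to $\nu(ds_a)\,dx_{a1}\cdots dx_{a,r-1}$, restricted to vectors with all coordinates at least $1/(2r)$. This law is symmetric in the coordinates, and it has three properties.
\begin{enumerate}
\item[(i)] Any $r-1$ coordinates sum to at most $1+s_1-1/(2r)=1$. In particular, the valuations are monotone.
\item[(ii)] $\Pr[s_a=s_1]\le e(s_0/s_1)^r$. Indeed, the slice at $s_a=s$ has volume proportional to $(1/2+s)^{r-1}$, which varies by a factor of at most $(1+1/r)^{r-1}\le e$.
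\item[(iii)] Given all coordinates but one, there is a $\sigma\in[s_0,s_1]$ such that $s_a\in[\sigma,s_1]$ and the conditional probability that $s_a\ge z$ is $(\sigma/z)^r$ for $z\in[\sigma,s_1]$.
\end{enumerate}
Call $a$ \emph{complete} if all $r$ of its labels appear among the bidders, and \emph{clean} if each appears exactly once.

\emph{A seller who knows $x$.} If some $a$ is complete, she sells its parts at prices $x_{aj}$ to bidders with the corresponding labels. Otherwise she sells the grand bundle to bidder $1$ at price $1$. No part contains another part, so this is truthful. Among $n$ bidders, each $a$ is complete with probability at least
\[
n(n-1)\cdots(n-r+1)\left(\frac\rho n\right)^r\left(1-\frac{r\rho}n\right)^{n-r}\ge\frac78\,\rho^r,
\]
and two given indices are both complete with probability at most $\rho^{2r}$. So some $a$ is complete with probability at least $\frac7{16}-\frac18>\frac14$. Hence $\rev_n(D)\ge1+s_0/4=1+3\eps$ for every $x$.

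\emph{A prior-independent seller with $k\le\kappa n$ bidders.} Condition on the labels. By (i) and the choice of partitions, an allocation has welfare above $1$ only if it serves all $r$ labels of a single $a$, in which case its welfare is $1+s_a$. Let $y_a$ be the probability that the mechanism does this, and let $U_a\ge0$ be the total utility of the bidders with labels $(a,\cdot)$. Revenue is welfare minus utility, so it is at most
\[
1+\sum_{a\text{ complete}}(s_ay_a-U_a).
\]
Each term is at most $s_1$.

Suppose that $a$ is clean. Fix $j$ and all entries of $x$ other than $x_{aj}$, and regard $y_a$ as a function of $s_a$. Only the bidder with label $(a,j)$ has a valuation that depends on $s_a$. She receives a proper subset containing $P_{aj}$ with probability at least $y_a$. Apply Fact~\ref{fact:myerson}, with net payments as in Lemma~\ref{lem:lb-mu}. Her utility is at least $\int_\sigma^{s_a}y_a(z)\,dz$. By (iii), the conditional expectation of this quantity is
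\[
\int_\sigma^{s_1}y_a(z)\left(\frac\sigma z\right)^rdz=\int_\sigma^{s_1}\frac{z\,y_a(z)}{r}\cdot\frac{r\sigma^r}{z^{r+1}}\,dz,
\]
which is the conditional expectation of $\frac1rs_ay_a\one(s_a<s_1)$. Take expectations and sum over the $r$ bidders. By (ii),
\[
\E[s_ay_a-U_a]\le s_1\Pr[s_a=s_1]\le es_1(s_0/s_1)^r.
\]

By union bounds, the expected number of complete indices is at most $M(\kappa\rho)^r=\kappa^r/2$, and the expected number that are complete but not clean is at most $Mr(\kappa\rho)^{r+1}=r\kappa^{r+1}\rho/2$. Since $\kappa\le1/\eps$, the average revenue is at most
\[
1+\frac{es_1}{2}\,2^{-r}+\frac{\kappa^{r+1}\rho}{4}\le1+\eps<(1-\eps)(1+3\eps).
\]
So an auction with $K\le\kappa n$ almost surely violates the guarantee for some $x$.
\end{proof}

\subsection{Proofs from Section~\ref{sec:asym}}\label{app:asym}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
Let $g_i$ be the grand-bundle value under $D_i$, and let $p$ be the least $x\ge0$ with $\sum_i\Pr[g_i>x]\le1/\kappa$. Then $\sum_i\Pr[g_i\ge p]\ge1/\kappa$. Split the pool into two halves, each with $\kappa/2$ copies of every bidder. Each half contains a grand-bundle value of at least $p$ with probability at least $1-e^{-1/2}$. Since $(1-e^{-1/2})^2>1/7$, we get $p\le7\E[g_{(2)}]$.

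Let $V$ be the expected optimal welfare of those among the original $n$ bidders who have $g_i\le p$. As $\kappa\ge4$, the argument of Theorem~\ref{thm:upper} shows that the optimal revenue $\rev$ is at most $V+\beta p/\kappa$.

Now $A$ is a random $n'$-element subset of the pool. It is independent of the valuations, and it misses all copies of a given bidder with probability at most $(1-1/n)^{n'}\le\eps$. For each $i$, designate one copy, chosen from $A$ if possible and without looking at the valuations. Take an optimal allocation to the designated copies with $g\le p$, and discard the copies outside $A$. The remaining welfare has expectation at least $(1-\eps)V$, and it is always at most $W(A\setminus\{\ast\})+p\cdot\one(\ast\in A)$. Since $1/\kappa\le n'/N$,
\[
(1-\eps)\rev\le\E[W(A\setminus\{\ast\})]+(\beta+1)\frac{n'}N\,p\le\E[W(A\setminus\{\ast\})]+\frac\eps2\,\E[g_{(2)}].
\]
Theorem~\ref{thm:priorfree}, applied with $n'$ in place of $n$, completes the proof.
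\end{proof}

\end{document}
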